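\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,enumerate}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{notation}[para]{Notation}
\newtheorem{notationremarks}[para]{Notation and Remarks}
\newtheorem{definitions}[para]{Definitions}
\newtheorem{definitionremarks}[para]{Definition and Remarks}
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{proposition}[para]{Proposition}
\newtheorem{corollary}[para]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\numberwithin{equation}{para}

\newcommand\HH{{\bf H}}
\newcommand\FF{{\bf F}}
\newcommand\QQ{{\bf Q}}
\newcommand\ZZ{{\bf Z}}
\newcommand\CC{{\bf C}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\nbhd}{nbhd}
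\DeclareMathOperator{\Isom}{Isom}

\begin{document}

\title{Homology rank, $k$-freeness and hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed, orientable hyperbolic $3$-manifold $M$ with $k$-free fundamental group has volume at least $\pi(k-1)-\frac\pi2\log 3k$. For $k=3,4,5$ we obtain the bounds $3.47$, $6.11$ and $8.87$, in place of the known bounds $3.08$, $3.57$ and $3.77$. For large $k$ the known bounds had slope less than $1/157$. It follows that for every prime $p$ we have $\dim H_1(M;\FF_p)\le\frac1\pi\vol M+\frac12\log(\vol M+6)+3$, unless $\pi_1(M)$ contains a surface group whose genus is less than this bound. It also follows, with no topological hypothesis, that $\vol M\le6.11$ implies $\dim H_1(M;\FF_2)\le7$. The proofs rest on an elementary count in a tree, which also yields the $\log(2k-1)$ Theorem in every dimension.
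\end{abstract}

\maketitle

\section{Introduction}

The volume of a closed hyperbolic $3$-manifold $M$ bounds its homology: there is a constant $\lambda$ such that
$$\dim H_1(M;\FF_p)\le\lambda\cdot\vol M$$
for every prime $p$. Agol, Leininger and Margalit \cite{alm} obtained $\lambda=334.08$. Guzman and Shalen lowered this to $168.602$ in \cite{ratioI}, and in \cite{ratioII} to $157.763$ for manifolds without surface subgroups of genus $2$, $3$ or $4$.

These results belong to a program begun by Culler and Shalen \cite{paradoxical}, in which homology is related to volume through free subgroups. A group is \emph{$k$-free} if all its subgroups of rank at most $k$ are free. Large homology makes $\pi_1(M)$ $k$-free unless there is a surface subgroup of small genus. The geometric problem of the program is therefore to decide how large $M$ must be when $\pi_1(M)$ is $k$-free.

The known lower bounds for $\vol M$ are $3.08$ for $k=3$ (see \cite{accs}, \cite{acs}), $3.57$ for $k=4$, and $3.77$ for $k=5$. The last two are proved in \cite{kfree}, which refines \cite{fourfree}. For large $k$, the best published bound appears to come from the inequalities $k<\rank\pi_1(M)<1+157.497\cdot\vol M$ of \cite{ratioII}. Theorem \ref{volume} and Corollary \ref{numbers} below show that in fact each unit of $k$ costs about $\pi$ units of volume.

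\begin{theoremA}
Let $M$ be a closed, orientable hyperbolic $3$-manifold, and let $L$ be the length of a shortest closed geodesic in $M$. If $\pi_1(M)$ is $k$-free, where $k\ge2$, then
$$\vol M\ge\pi(k-1)-\frac\pi2L
\qquad\text{and}\qquad
\vol M\ge\pi(k-1)-\frac\pi2\log3k.$$
For $k=3,4,5,6$ the volume exceeds $3.47$, $6.11$, $8.87$, $11.71$ respectively.
\end{theoremA}

The consequences for homology, proved in Theorems \ref{linear} and \ref{small}, are as follows.

\begin{theoremB}
Let $M$ be a closed, orientable hyperbolic $3$-manifold and let $p$ be a prime. Set $V=\vol M$ and $\nu=V/\pi+\frac12\log(V+6)$.
\begin{enumerate}
\item If $\pi_1(M)$ contains no closed orientable surface group of genus $g$ with $2\le g\le\nu+1$, then $\dim H_1(M;\FF_p)\le\nu+3$.
\item If $M$ is non-Haken, then $\dim H_1(M;\FF_2)\le3\nu+3$.
\item If $V\le1.38$, then $\dim H_1(M;\FF_p)\le3$. If $V\le3.47$, then $\dim H_1(M;\FF_2)\le5$. If $V\le6.11$, then $\dim H_1(M;\FF_2)\le7$.
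\end{enumerate}
\end{theoremB}

The coefficients of $V$ in (1) and (2) are $1/\pi$ and $3/\pi$. The three conclusions in (3) were known for $V\le1.22$, $V\le3.08$ and $V\le3.69$, by \cite{acs}, \cite{singulartwo} and \cite{kfree} respectively.

We do not determine the best constant $\lambda$ that is valid for all $M$, and the range of genera excluded in (1), unlike the range in \cite{ratioII}, grows with the volume. Nor do we claim that the slope $\pi$ in Theorem A is optimal.

The earlier results all depend on the $\log(2k-1)$ Theorem (\cite{paradoxical}, \cite{accs}, \cite[Theorem 4.1]{acs}). Its proof uses a paradoxical decomposition of the Patterson--Sullivan measure, together with the tameness and density theorems for Kleinian groups. Our method needs none of these, and it proves the following generalization (Theorem \ref{log}).

\begin{theoremC}
Let $\gamma_1,\dots,\gamma_k$ freely generate a discrete subgroup of $\Isom(\HH^n)$, where $n\ge2$, and let $x\in\HH^n$. Then the $2k$ half-spaces $\{y:\dist(y,\gamma_i^{\pm1}x)<\dist(y,x)\}$, seen from $x$, subtend solid angles whose sum is at most that of the whole sphere.
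\end{theoremC}

For $n=3$ this is exactly the $\log(2k-1)$ Theorem. The case $n=2$ is due to He \cite{he}. Inequalities of a related form, involving a critical exponent or a volume entropy, were proved by Hou \cite{hou} and by Balacheff and Merlin \cite{bm}. Theorem A also has an asymptotic counterpart in every dimension, which is Corollary \ref{higher}.

To explain the method, we first sketch the proof of Theorem C. Join $gx$ to $g\gamma_ix$ for each $g$ in the group and each $i$. Since the group is free, this makes the orbit of $x$ into a tree. A ball of radius $R$ contains at least as many vertices of the tree as it contains edges. Now average over the center of the ball. One finds that the volumes of the $k$ lenses $\nbhd_R(x)\cap\nbhd_R(\gamma_ix)$ add up to at most the volume of $\nbhd_R(x)$. Theorem C is the limit of this statement as $R\to\infty$.

For Theorem A we replace $x$ by a line $A$ covering a shortest closed geodesic, and we consider the rays that leave $A$ perpendicularly. We build $\pi_1(M)$ from the stabilizer of $A$ by adding one generator at a time, always taking a new element $w$ for which $D=\dist(A,wA)$ is least. Each subgroup that arises determines a Voronoi region about $A$. Some of the rays stay in this region forever, and their number decreases as the subgroup grows.

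Suppose that adding $w$ produces a free product. The count above, made in the Bass--Serre tree, then shows that the rays lost at this step have measure at least $4\pi/\cosh D$. By the choice of $w$, the initial segments of these rays of length $D/2$ are embedded in $M$. They fill a volume of at least $\pi(1-1/\cosh D)$. A short generator thus accounts for many short segments and a long generator for few long ones, and in either case the volume is close to $\pi$. The hypothesis of Theorem A provides $k-1$ steps of this kind, and the deficits add up to at most $\pi L/2$. We never need to find a large embedded ball in $M$.

Averaging the inequality between edges and vertices of a forest is a form of the mass transport principle of percolation theory \cite{blps}. The choice of generators is modeled on Gromov's short bases \cite{gromov}. The constant $\pi$ already occurs in \cite[Corollary 10.5]{accs} and \cite[Section 4]{acs}, as the limiting lower bound for the volume of one tube or cusp; this corresponds to the first of our steps.

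Section \ref{voronoi} sets up the Voronoi regions. Section \ref{shadows} contains the one explicit estimate in $\HH^3$ that we need. The central results, Propositions \ref{tree} and \ref{central}, are proved in Section \ref{central section} and are applied there to volume. Section \ref{numerical} gives the numerical bounds and the applications to homology.

We write $H\le\Gamma$ to mean that $H$ is a subgroup of $\Gamma$, and $\nbhd_R(A)$ for the set of points at distance less than $R$ from a set $A$. Incompressible surfaces are understood to be closed, connected, embedded and two-sided.

\section{The Voronoi region of a point or a line}\label{voronoi}

\begin{notation}\label{setting}
In this section, and in \ref{tree} and \ref{chain}--\ref{free steps}, we work with a pair $(\Gamma,A)$ of one of two kinds.
\begin{enumerate}[(i)]
\item $\Gamma\le\Isom(\HH^n)$ is discrete and torsion-free, $n\ge2$, and $A$ is a single point.
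\item $\Gamma\le\Isom_+(\HH^3)$ is discrete, torsion-free and cocompact, and $A$ is the axis of a non-trivial element of $\Gamma$.
\end{enumerate}
We denote by $P$ the stabilizer of $A$ in $\Gamma$. It is trivial in Case (i). In Case (ii) it is infinite cyclic, and we let $L$ denote the translation length of a generator.

In both cases $A/P$ is compact and the translates of $A$ form a locally finite family. Hence for each $D$, the elements $g\in\Gamma$ with $\dist(A,gA)\le D$ make up finitely many double cosets $PgP$.
\end{notation}

\begin{notationremarks}\label{polar}
Let $U$ be the set of unit vectors normal to $A$. For $u\in U$ let $c_u:[0,\infty)\to\HH^n$ be the geodesic ray with initial velocity $u$, so that $\dist(c_u(t),A)=t$. In the coordinates $(u,t)$ the volume element is $G'(t)\,dt\,d\mu(u)$, where $\mu$ and $G$ are as follows.

In Case (i), $\mu$ is the usual measure on the unit sphere $U$, and $G(R)=\int_0^R\sinh^{n-1}t\,dt$.

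In Case (ii), $\mu$ is the product of arclength along $A$ and angle about $A$, and
\begin{equation}\label{G}
G(R)=\tfrac12\sinh^2R=\tfrac14(\cosh2R-1),\qquad\mu(U/P)=2\pi L.
\end{equation}

For any non-empty set $B\subset\HH^n$, the triangle inequality shows that
\begin{equation}\label{monotone}
t\mapsto\dist(c_u(t),B)-t\quad\text{is non-increasing.}
\end{equation}
If $B\ne A$ is a translate of $A$, then $\cosh^2\dist(\cdot,A)-\cosh^2\dist(\cdot,B)$ is a non-zero real-analytic function. The points equidistant from $A$ and $B$ therefore form a set of measure zero.
\end{notationremarks}

\begin{definitions}\label{defs}
Suppose that $P\le H\le\Gamma$. The \emph{Voronoi region} of $H$ is
$$X_H=\{y\in\HH^n:\dist(y,A)<\dist(y,hA)\text{ for every }h\in H-P\}.$$
By (\ref{monotone}), the set of $t$ with $c_u(t)\in X_H$ is an initial interval of $[0,\infty)$. We denote its length by $\tau_H(u)\in[0,\infty]$. The function $\tau_H$ is $P$-invariant, and it decreases as $H$ grows. We set
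$$E(H)=\{u\in U/P:\tau_H(u)=\infty\},\qquad a(H)=\mu(E(H)).$$
In particular $a(P)=\mu(U/P)$.

For $R>0$ we denote by $v_H(R)$ the volume of the image of $\nbhd_R(A)$ in $\HH^n/H$.
\end{definitions}

\begin{lemma}\label{growth}
If $P\le H\le\Gamma$, then
$$\vol(\HH^n/H)=\int_{U/P}G(\tau_H)\,d\mu
\qquad\text{and}\qquad
\lim_{R\to\infty}\frac{v_H(R)}{G(R)}=a(H).$$
\end{lemma}

\begin{proof}
The sets $hX_H$, for $hP\in H/P$, are pairwise disjoint. By \ref{setting} and \ref{polar} they cover $\HH^n$ up to a set of measure zero. Thus $X_H/P$ is identified with a subset of full measure in $\HH^n/H$, and the first formula follows.

A point of $X_H$ lies in $H\cdot\nbhd_R(A)$ if and only if it lies in $\nbhd_R(A)$. Hence
$$v_H(R)=\int_{U/P}G(\min(R,\tau_H))\,d\mu.$$
After division by $G(R)$, the integrand is at most $1$ and converges pointwise to the characteristic function of $E(H)$. The second formula follows by dominated convergence.
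\end{proof}

\begin{definitionremarks}\label{shadow def}
Let $B\ne A$ be a point in Case (i), or a line in Case (ii). The \emph{shadow} of $B$ on $A$ is the set of $u\in U$ such that $\dist(c_u(t),B)<t$ for some $t$. We denote its measure by $s(A,B)$. Since some isometry interchanges $A$ and $B$, we have $s(A,B)=s(B,A)$.

If $A$ and $B$ are points at distance $d$, the shadow consists of the directions of the rays from $A$ that cross the perpendicular bisector of $AB$. This is a spherical cap whose angular radius $\theta$ satisfies $\cos\theta=\tanh(d/2)$. For $n=3$ its area is $4\pi/(1+e^d)$.
\end{definitionremarks}

\begin{lemma}\label{lens}
For $A$ and $B$ as in \ref{shadow def}, we have
$$\liminf_{R\to\infty}\frac{\vol(\nbhd_R(A)\cap\nbhd_R(B))}{G(R)}\ge2s(A,B).$$
\end{lemma}

\begin{proof}
The intersection contains the set $Y=\{y:\dist(y,B)<\dist(y,A)<R\}$. It also contains the congruent set obtained by exchanging $A$ and $B$, which is disjoint from $Y$.

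If $u$ lies in the shadow, then by (\ref{monotone}) there is a number $t_u$ such that $c_u(t)\in Y$ for $t_u<t<R$. Hence $\vol Y/G(R)$ is at least the integral over the shadow of $\max(0,1-G(t_u)/G(R))$. By monotone convergence this integral tends to $s(A,B)$.
\end{proof}

\section{The shadow of a line in $\HH^3$}\label{shadows}

In this section $A$ and $B$ are lines in $\HH^3$ at distance $D>0$. We set $q=e^{-D}$, and we write $dz$ for area in $\CC$.

\begin{lemma}\label{integral}
There is a complex number $b$ with $|b|=q$ such that
$$s(A,B)\ge2\int_{|z|<1}\frac{dz}{|z+b|\,|z+b^{-1}|}.$$
\end{lemma}

\begin{proof}
Use the upper half-space model, and normalize so that $A$ has endpoints $0,\infty$ and $B$ has endpoints $e^{\pm\delta}$ for some $\delta\in\CC$. The map $\xi\mapsto(\xi-1)/(\xi+1)$ takes $A$ and $B$ to the lines with endpoints $\pm1$ and $\pm\tanh(\delta/2)$. Hence one of the two numbers $\tanh(\delta/2)^{\pm1}$ has modulus $q$. We call it $b$.

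A normal ray to $A$ is determined by its endpoint $\xi=e^\zeta$, and $\mu$ is the area measure in the coordinate $\zeta\in\CC/2\pi i\ZZ$. Suppose that $\xi$ is not an endpoint of $B$, and move $\xi$ to $\infty$ by an isometry. Then $A$ and $B$ become semicircles, whose radii $r_A$ and $r_B$ satisfy
$$\frac{r_B}{r_A}=\frac{|\xi|\,|e^\delta-e^{-\delta}|}{|\xi-e^\delta|\,|\xi-e^{-\delta}|}=\frac{|\sinh\delta|}{|\cosh\zeta-\cosh\delta|}.$$
The ray becomes the vertical ray from the top of $A$. Its point at height $T$ is at distance $\log(T/r_A)$ from $A$, and at distance $\log(T/r_B)+o(1)$ from $B$. The ray therefore belongs to the shadow whenever $|\cosh\zeta-\cosh\delta|<|\sinh\delta|$.

Define $z$ by $\cosh\zeta=\cosh\delta+z\sinh\delta$. The condition just found is $|z|<1$. The map $\zeta\mapsto z$ is two-to-one from $\CC/2\pi i\ZZ$ onto $\CC$ away from its two critical points, and
$$\left|\frac{dz}{d\zeta}\right|^2=\left|\frac{\cosh^2\zeta-1}{\sinh^2\delta}\right|=|z+b|\,|z+b^{-1}|.$$
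The lemma follows by changing variables.
\end{proof}

\begin{proposition}\label{shadow bound}
If $D\ge\log2$, then $s(A,B)\ge2\pi/\cosh D$.
\end{proposition}

\begin{proof}
Set $Q=q^2$, so that $Q\le1/4$. Let $b$ be given by Lemma \ref{integral}. We shall apply Jensen's inequality to the measure $dz/|z+b|$ on the unit disk. Let $m$ be the total mass of this measure, and let $\langle\,\cdot\,\rangle$ denote the mean with respect to it.

In polar coordinates centered at $-b$, the measure is the product of $d\theta$ with arclength on the chord through $-b$ that makes an angle $\theta\in[0,\pi)$ with the direction of $b$. This chord has length $\ell=2\sqrt{1-Q\sin^2\theta}$, and its midpoint is
$$z_\theta=-b\sin^2\theta+ib\sin\theta\cos\theta.$$
Set
$$\sigma=\frac1m\int_0^\pi\ell\sin^2\theta\,d\theta.$$
As $\ell$ is a decreasing function of $\sin^2\theta$, we have $\sigma\le1/2$. By the symmetry $\theta\mapsto\pi-\theta$ we have $\langle z\rangle=-b\sigma$. The mean of $|z|^2$ along a chord is $|z_\theta|^2+\ell^2/12=(1+2Q\sin^2\theta)/3$, so that $\langle|z|^2\rangle\le(1+Q)/3$. Hence
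$$\langle|z+b^{-1}|^2\rangle\le\frac1Q+1+\frac{1+Q}3=\frac{(1+Q)(1+Q/3)}Q.$$
Lemma \ref{integral} and the convexity of $t\mapsto t^{-1/2}$ now give
\begin{equation}\label{jensen}
s(A,B)\ge\frac{2mq}{\sqrt{(1+Q)(1+Q/3)}}.
\end{equation}

For $0\le x\le1/4$ we have $\sqrt{1-x}\ge1-x/2-x^2/6$, as one sees by squaring. Therefore
$$m=\int_0^\pi\ell\,d\theta\ge2\pi\left(1-\frac Q4-\frac{Q^2}{16}\right).$$
It follows that
$$\left(\frac m{2\pi}\right)^2(1+Q)\ge\left(1-\frac Q2-\frac{Q^2}{16}\right)(1+Q)=1+\frac Q2-\frac{9Q^2}{16}-\frac{Q^3}{16}\ge1+\frac Q3.$$
The last step holds because $9Q/16+Q^2/16\le37/256<1/6$. Substituting in (\ref{jensen}), we obtain $s(A,B)\ge4\pi q/(1+Q)=2\pi/\cosh D$.
\end{proof}

\section{The central results}\label{central section}

\begin{proposition}\label{tree}
Let $(\Gamma,A)$ be as in \ref{setting}. Suppose that $P\le H\le\Gamma$, that $w\in\Gamma$ is non-trivial, and that $K=\langle H,w\rangle$ is the free product $H*\langle w\rangle$. Then
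$$a(H)-a(K)\ge2s(A,wA).$$
\end{proposition}

\begin{proof}
Let $T$ be the graph with vertex set $K/H$ which has, for each $g\in K$, one edge joining $gH$ to $gwH$. It is the Bass--Serre graph of $K$, regarded as an HNN extension of $H$ along the trivial group. In particular $T$ is a tree.

Fix $R>0$ and set $N=\nbhd_R(A)$. For $y\in\HH^n$ define
$$\mathcal V(y)=\{gH\in K/H:y\in gHN\},\qquad
\mathcal E(y)=\{g\in K:y\in g(N\cap wN)\}.$$
Since $P\le H$, distinct cosets $gH$ give disjoint families of translates of $A$. Hence $\mathcal V(y)$ is finite by local finiteness. Every edge in $\mathcal E(y)$ has both its endpoints in $\mathcal V(y)$, so these two sets form a finite forest. The forest is non-empty exactly when $y\in KN$. Writing $\mathbf 1_{KN}$ for the characteristic function of $KN$, we therefore have
\begin{equation}\label{count}
\#\mathcal E(y)\le\#\mathcal V(y)-\mathbf 1_{KN}(y).
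\end{equation}

The three terms of (\ref{count}) are $K$-invariant functions of $y$. Their integrals over $\HH^n/K$ are $\vol(N\cap wN)$, $v_H(R)$ and $v_K(R)$ respectively. Thus
$$\vol(N\cap wN)\le v_H(R)-v_K(R).$$
Now divide by $G(R)$, let $R\to\infty$, and apply Lemmas \ref{growth} and \ref{lens}.
\end{proof}

\begin{theorem}\label{log}
Let $\gamma_1,\dots,\gamma_k$ freely generate a discrete subgroup of $\Isom(\HH^n)$, where $n\ge2$, and let $x\in\HH^n$. Then
$$\sum_{i=1}^k2s(x,\gamma_ix)\le\vol S^{n-1}.$$
In particular, if $n=3$ and $d_i=\dist(x,\gamma_ix)$, then $\sum_i1/(1+e^{d_i})\le1/2$.
\end{theorem}

\begin{proof}
Take $A=\{x\}$. For $i=1,\dots,k$ apply Proposition \ref{tree} with $H=\langle\gamma_1,\dots,\gamma_{i-1}\rangle$ and $w=\gamma_i$, and add the resulting inequalities. The sum of their left sides is at most $a(\{1\})=\vol S^{n-1}$. The last assertion follows from \ref{shadow def}.
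\end{proof}

Since $\gamma_i$ and $\gamma_i^{-1}$ move $x$ by the same distance, this is Theorem C.

\begin{definitions}\label{chain}
Let $(\Gamma,A)$ be as in \ref{setting}, with $\Gamma$ cocompact. Set $H_0=P$. If $H_{j-1}$ has been defined and is not equal to $\Gamma$, choose $w_j\in\Gamma-H_{j-1}$ so as to minimize $D_j=\dist(A,w_jA)$, and set $H_j=\langle H_{j-1},w_j\rangle$.

The finiteness statement in \ref{setting} shows that the minimum exists. It also shows that any given element of $\Gamma$ lies in some $H_j$. As $\Gamma$ is finitely generated, the process stops, with $H_m=\Gamma$ for some $m$. We have $D_1\le\dots\le D_m$.

We call the index $j$ a \emph{free step} if $H_j$ is the free product $H_{j-1}*\langle w_j\rangle$. We denote the set of free steps by $J$, and we set $s_j=s(A,w_jA)$.
\end{definitions}

\begin{proposition}\label{central}
In the notation of \ref{chain}, we have
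$$\sum_{j\in J}2s_j\le\mu(U/P)
\qquad\text{and}\qquad
\vol(\HH^n/\Gamma)\ge\sum_{j\in J}2s_j\,G(D_j/2).$$
\end{proposition}

\begin{proof}
The sets $E(H_j)$ decrease with $j$. Hence the sets $Z_j=E(H_{j-1})-E(H_j)$ are pairwise disjoint subsets of $U/P$. For $j\in J$, Proposition \ref{tree} gives $\mu(Z_j)\ge2s_j$. This proves the first inequality.

Let $u\in U$ represent a point of $Z_j$, let $0\le t<D_j/2$, and let $g\in\Gamma-P$. If $g\in H_{j-1}$, then $\dist(c_u(t),gA)>t$ because $\tau_{H_{j-1}}(u)=\infty$. If $g\notin H_{j-1}$, then $\dist(A,gA)\ge D_j$ by the choice of $w_j$, and so
$$\dist(c_u(t),gA)\ge D_j-t>t.$$
Thus $c_u(t)\in X_\Gamma$. We have shown that $\tau_\Gamma\ge D_j/2$ on $Z_j$. The second inequality now follows from the first formula of Lemma \ref{growth}.
\end{proof}

\begin{lemma}\label{free steps}
In the notation of \ref{chain}, if $\Gamma$ is $k$-free, then $\#J\ge k-\rank P$.
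\end{lemma}

\begin{proof}
The fundamental group of a closed aspherical manifold of dimension at least $2$ is not free, so $\rank\Gamma>k$. At each step the rank of $H_j$ increases by at most $1$.

For an integer $r$ with $\rank P<r\le k$, let $j$ be the least index with $\rank H_j\ge r$. Then $H_{j-1}$ and $H_j$ have ranks $r-1$ and $r$, and both are free. The natural map $H_{j-1}*\langle w_j\rangle\to H_j$ is a surjection between free groups of rank $r$, and is therefore an isomorphism. Thus $j\in J$. Distinct values of $r$ give distinct indices $j$.
\end{proof}

The next lemma will allow us to apply Proposition \ref{shadow bound}.

\begin{lemma}\label{distance}
Let $M=\HH^3/\Gamma$ be closed and orientable, with $\Gamma$ $2$-free, and let $A$ be a line covering a shortest closed geodesic of $M$. Then $\dist(A,wA)>\log2$ for every $w\in\Gamma-P$.
\end{lemma}

\begin{proof}
Let $f$ generate $P$. Since $\Gamma$ is discrete and cocompact, the lines $A$ and $wA$ have no common endpoint. Choose $x\in A$ and $x'\in wA$ realizing $D=\dist(A,wA)$. After multiplying $w$ on the right by a power of $f$, we may assume that $\dist(x',wx)\le L/2$. Set $d=\dist(x,wx)$. The triangle with vertices $x$, $x'$, $wx$ is degenerate or has a right angle at $x'$, so
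$$\cosh d\le\cosh D\cosh(L/2).$$

We have $d\ge L$, because $L$ is the least translation length in $\Gamma$. The elements $f$ and $w$ do not commute, so by $2$-freeness they freely generate a free group. They move $x$ by distances $L$ and $d$. Theorem \ref{log} therefore gives $d\ge\log3$. Hence
$$\cosh D\ge\frac{\max(\cosh L,\,5/3)}{\cosh(L/2)}.$$
The right side decreases for $L\le\log3$ and increases for $L\ge\log3$. Its minimum is $5\sqrt3/6$, which exceeds $5/4=\cosh(\log2)$.
\end{proof}

\begin{theorem}\label{volume}
Let $M$ be a closed, orientable hyperbolic $3$-manifold, and let $L$ be the length of a shortest closed geodesic in $M$. If $\pi_1(M)$ is $k$-free, where $k\ge2$, then
$$\vol M\ge\pi(k-1)-\frac\pi2L.$$
\end{theorem}

\begin{proof}
Write $M=\HH^3/\Gamma$, let $A$ cover a shortest closed geodesic, and use the notation of \ref{chain}. By Lemma \ref{distance} and Proposition \ref{shadow bound}, we have $s_j\cosh D_j\ge2\pi$ for every $j$. With (\ref{G}) this gives
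$$2s_j\,G(D_j/2)=\tfrac12s_j(\cosh D_j-1)\ge\pi-\tfrac12s_j.$$
The first inequality of Proposition \ref{central} says that $\sum_{j\in J}s_j\le\pi L$. The second then yields
$$\vol M\ge\pi\cdot\#J-\frac\pi2L.$$
Finally, $\#J\ge k-1$ by Lemma \ref{free steps}.
\end{proof}

\begin{corollary}\label{higher}
Fix $n\ge2$, and let $\beta$ be the volume of the Euclidean unit ball of dimension $n-1$. Then every closed hyperbolic $n$-manifold with $k$-free fundamental group has volume at least
$$\left(\frac{2\beta}{n-1}-o(1)\right)k,$$
where the term $o(1)$ depends only on $n$ and $k$, and tends to $0$ as $k\to\infty$.
\end{corollary}

\begin{proof}
Take $A$ to be a point. By Lemma \ref{free steps} there are at least $k$ free steps. By \ref{shadow def}, $s_j$ is a decreasing function $s(D_j)$ of $D_j$ alone, and $s(D)\sim\beta\cosh^{1-n}(D/2)$ as $D\to\infty$. Also $G(D/2)\sim\cosh^{n-1}(D/2)/(n-1)$. Hence $2s(D)G(D/2)\to2\beta/(n-1)$.

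If $j$ is the $r$-th free step, the first inequality of Proposition \ref{central} gives $2r\,s(D_j)\le\vol S^{n-1}$. Thus $D_j$ is bounded below by a quantity that depends only on $n$ and $r$, and tends to infinity with $r$. The corollary follows from the second inequality of Proposition \ref{central}.
\end{proof}

\section{Numerical bounds and homology}\label{numerical}

\begin{notationremarks}\label{ball}
Throughout this section $M$ is a closed, orientable hyperbolic $3$-manifold, $V$ is its volume, and $L$ is the length of a shortest closed geodesic. We set $h_p=\dim H_1(M;\FF_p)$.

Every ball of radius $L/2$ in $\HH^3$ embeds in $M$, so that
\begin{equation}\label{ball eq}
V\ge\pi(\sinh L-L).
\end{equation}
For $L\ge0$ we have
$$3(\sinh L-L)+6-e^L\ge\tfrac12e^L-3L+\tfrac92\ge\tfrac{15}2-3\log6>0.$$
Hence (\ref{ball eq}) implies
\begin{equation}\label{systole}
L\le\log(V+6).
\end{equation}
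\end{notationremarks}

\begin{corollary}\label{numbers}
If $\pi_1(M)$ is $k$-free, where $k\ge2$, then $V\ge\pi(k-1)-\frac\pi2\log3k$. For $k=3,4,5,6$ the volume $V$ exceeds $3.47$, $6.11$, $8.87$, $11.71$ respectively.
\end{corollary}

\begin{proof}
Let $x>0$ satisfy $\sinh x-x/2\ge k-1$. We claim that $V\ge\pi(k-1-x/2)$. If $L\le x$, this follows from Theorem \ref{volume}. If $L\ge x$, it follows from (\ref{ball eq}).

The number $x=\log3k$ satisfies the condition, because $k+2\ge\log3k+1/(3k)$. This gives the first assertion. The second follows from the table below.
$$\begin{array}{c|c|c|c}
k&x&\sinh x-x/2&\pi(k-1-x/2)\\\hline
3&1.79&2.016\ldots&3.471\ldots\\
4&2.11&3.008\ldots&6.110\ldots\\
5&2.35&4.020\ldots&8.874\ldots\\
6&2.54&5.030\ldots&11.718\ldots
\end{array}$$
\end{proof}

This completes the proof of Theorem A. The passage to homology uses the following known fact (compare \cite[Section 7]{accs}), whose short proof we include.

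\begin{lemma}\label{surface}
Let $k\ge2$, and suppose that $h_p\ge k+2$ for some prime $p$. Then either $\pi_1(M)$ is $k$-free, or it contains a closed orientable surface group of genus $g$ with $2\le g\le k-1$.
\end{lemma}

\begin{proof}
By \cite[Proposition 1.1]{sw}, the hypothesis implies that every subgroup of rank at most $k$ has infinite index. Suppose that one such subgroup is not free. By Grushko's theorem it has a non-cyclic, freely indecomposable free factor $K$ of some rank $r\le k$.

By \cite{scott}, the manifold $\HH^3/K$ has a compact core $C$, which we may take to be irreducible. It is aspherical, and its boundary is non-empty and incompressible. No boundary component is a sphere or a torus. A boundary component of genus $g$ therefore satisfies
$$1\le g-1\le-\chi(C)=b_1(C)-b_2(C)-1.$$
If $g\ge r$, this forces $b_1(C)=r$ and $b_2(C)=0$. Stallings \cite{stallings} showed that in a group with trivial second rational homology, elements that are linearly independent in the first rational homology freely generate a free group. So $K$ would be free, a contradiction. Hence $g\le r-1\le k-1$.
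\end{proof}

\begin{para}\label{quoted}
We shall also use the following published results.
\begin{enumerate}[(a)]
\item If $k\ge3$ and $h_2\ge\max(3k-4,6)$, then either $\pi_1(M)$ is $k$-free, or $M$ contains an incompressible surface of genus $g$ with $2\le g\le k-1$. This is proved in \cite{singulartwo}; see also the proof of \cite[Theorem 6.8]{cds}.
\item If $M$ contains an incompressible surface of genus $2$ and has Heegaard genus at least $6$, then $V>6.45$ \cite[Theorem 6.5]{cds}. If $M$ contains an incompressible surface of genus $2$ or $3$ and has Heegaard genus at least $8$, then $V>6.89$ \cite[Theorem 7.4]{ds}.
\item Either some shortest closed geodesic of $M$ has an embedded tube of radius greater than $(\log3)/2$, or $\pi_1(M)$ has a finite-index subgroup of rank $2$. This is a consequence of \cite{gmt}; see \cite[Section 7]{acs}.
\item An embedded tube about a closed geodesic of $M$ has volume less than $0.91\,V$ \cite[Corollary 4.4]{prz}.
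\end{enumerate}
\end{para}

\begin{theorem}\label{linear}
Set $\nu=V/\pi+\frac12\log(V+6)$.
\begin{enumerate}
\item If $\pi_1(M)$ contains no closed orientable surface group of genus $g$ with $2\le g\le\nu+1$, then $h_p\le\nu+3$ for every prime $p$.
\item If $M$ is non-Haken, then $h_2\le3\nu+3$.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $k=\lfloor V/\pi+L/2\rfloor+2$. Then $\pi(k-1)-\pi L/2>V$, so by Theorem \ref{volume} the group $\pi_1(M)$ is not $k$-free. By (\ref{systole}) we have $k\le\nu+2$.

Under the hypothesis of (1), there is no surface subgroup of genus $g$ with $2\le g\le k-1$. Lemma \ref{surface} therefore gives $h_p\le k+1\le\nu+3$.

If $M$ is non-Haken, we apply \ref{quoted}(a) with $\max(k,3)$ in the role of $k$. This gives $h_2\le\max(3k-5,5)$. We have $3k-5\le3\nu+1$. We also have $5<3\nu+3$, because $\nu>\frac12\log6>2/3$. This proves (2).
\end{proof}

\begin{theorem}\label{small}
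If $h_p\ge4$ for some prime $p$, then $V>1.38$. If $h_2\ge6$, then $V>3.47$. If $h_2\ge8$, then $V>6.11$.
\end{theorem}

\begin{proof}
Suppose that $h_p\ge4$. By Lemma \ref{surface}, $\pi_1(M)$ is $2$-free. A finite-index subgroup of $\pi_1(M)$ is not free, so none has rank $2$. By \ref{quoted}(c) we may choose a line $A$, covering a shortest closed geodesic, so that in the notation of \ref{chain} we have $D_1>\log3$.

The first step is free, so Propositions \ref{central} and \ref{shadow bound} give $2\pi L\ge2s_1\ge4\pi/\cosh D_1$. The embedded tube of radius $D_1/2$ therefore has volume
$$2\pi L\,G(D_1/2)\ge\pi\left(1-\frac1{\cosh D_1}\right)>\frac{2\pi}5.$$
By \ref{quoted}(d) we have $V>2\pi/(5\cdot0.91)>1.38$.

For the remaining assertions, note that the Heegaard genus of $M$ is at least $h_2$. If $h_2\ge6$, then \ref{quoted}(a) with $k=3$ shows that either $\pi_1(M)$ is $3$-free or $M$ contains an incompressible surface of genus $2$. In the first case $V>3.47$ by Corollary \ref{numbers}, and in the second $V>6.45$ by \ref{quoted}(b).

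If $h_2\ge8$, then \ref{quoted}(a) with $k=4$ shows that either $\pi_1(M)$ is $4$-free or $M$ contains an incompressible surface of genus $2$ or $3$. In the first case $V>6.11$ by Corollary \ref{numbers}, and in the second $V>6.89$ by \ref{quoted}(b).
\end{proof}

Theorems \ref{linear} and \ref{small} together give Theorem B.

\end{document}
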